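\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\p}[1]{\bigskip\noindent\emph{#1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}

\title[A polynomial-time solution to the twisting problem]{A polynomial-time solution to the twisting problem for topological polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether a post-critically finite topological polynomial is equivalent to a polynomial, and that returns either its Hubbard tree or its maximal Levy disks. The running time is polynomial in the size of the input, with no restriction on the degree, the number of post-critical points, or the critical orbits. In particular, the twisted rabbit problem can be solved in polynomial time for an arbitrary post-critically finite polynomial and an arbitrary twist.
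\end{abstract}
\maketitle

\section{Introduction}

A {\it topological polynomial} is an orientation-preserving branched cover $f:\C\to\C$ of degree $d\geq2$. Its {\it post-critical set} $P$ is the union of the forward orbits of its critical values. We always assume that $n=|P|$ is finite, and we call the points of $P$ {\it marked}. Two such maps $f,g$ are {\it equivalent} if $h_0f=gh_1$ for orientation-preserving homeomorphisms $h_0,h_1$ that match the post-critical sets and are isotopic relative to $P$.

A {\it Levy disk} is a disk $E$ containing at least two marked points such that some iterate of $f$ maps a disk isotopic to $E$ homeomorphically onto $E$. By the theorems of Thurston and Berstein--Levy, $f$ is equivalent to a polynomial if and only if it has no Levy disk, and that polynomial is unique up to affine conjugacy \cite{BFH,DH,hubbard}. In this case $f$ is {\it unobstructed}.

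These theorems do not say which alternative holds for a given map, or which polynomial occurs. Hubbard's twisted rabbit problem asks for the polynomial when $f=D_x^mR$ is the quadratic rabbit followed by a power of a Dehn twist. Bartholdi--Nekrashevych solved it in \cite{BN}. Further families were treated by Belk--Lanier--Margalit--Winarski \cite{BLMW} and Lanier--Winarski \cite{LW}, who let $n$ grow with $d=2$ and $d=3$, and by Mukundan--Winarski \cite{MW}, who let $d$ grow with $n=3$.

\p{The general twisting problem} In this paper the degree, the post-critical set, the polynomial and the twist are all arbitrary. Reduction to a list of base cases, as in \cite{BN,MW}, meets two difficulties here. The number of possible answers can be exponential in $n$. Also, once some twist is obstructed, lifting no longer shortens mapping classes by a definite factor (see \cite{BDP}). We show that the problem nevertheless has an efficient solution.

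\p{The input} Fix a base point $o$ and standard generators $x_p$, $p\in P$, of $\pi_1(\C\setminus P,o)$. Join $o$ by paths to its preimages $o_1,\dots,o_d$. The {\it wreath recursion} of $f$ records, for each $p$ and $i$, the endpoint of the lift of $x_p$ at $o_i$, and a word $w_{p,i}$ for the loop obtained by closing up this lift. We allow these words to be compressed as {\it straight-line programs}, that is, lists of rules that each define a word as a letter or as the product of two earlier words. Let $\|f\|$ be the number of bits in this description. Let $L$ be the greatest length of a word $w_{p,i}$, and set
$$K=30\,ndL.$$
Then $n$, $d$ and $\log K$ are all $O(\|f\|)$. Curves and trees are returned in normal coordinates, written in binary. All implied constants are absolute and effective.

\begin{theorem}\label{thm:main}
There is an algorithm that takes the wreath recursion of a post-critically finite topological polynomial $f$, runs in time $\|f\|^{O(1)}$, and decides whether $f$ is unobstructed.
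\begin{enumerate}
\item If $f$ is unobstructed, it returns the Hubbard tree $H$ of $f$ and the map $f^{-1}(H)\to H$. Each coordinate of $H$ has $O(n^5\log^3K)$ bits.
\item If $f$ is obstructed, it returns pairwise disjoint Levy disks such that every Levy disk is isotopic into one of them.
\end{enumerate}
\end{theorem}

The boundaries of the disks in (2), together with their essential iterated lifts, form the canonical obstruction; see \cite{BLMW,selinger}.

\begin{corollary}\label{cor:main}
The following problems can be solved in polynomial time.
\begin{enumerate}
\item Given two post-critically finite topological polynomials, at least one of them unobstructed, decide whether they are equivalent.
\item Given $f$, standard Dehn twist generators $D_1,\dots,D_r$ of the pure mapping class group of $(\C,P)$, and integers $m_1,\dots,m_r$ in binary, find the output of Theorem~\ref{thm:main} for $D_1^{m_1}\cdots D_r^{m_r}f$.
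\end{enumerate}
\end{corollary}

We do not treat the equivalence of two obstructed maps, or the numerical computation of coefficients.

\p{Example} For the map $D_x^mR_d$ of \cite{MW} with $d$ fixed, we have $n=3$ and $\log K=O(\log|m|)$. Since the critical point is periodic, Lemma~\ref{lem:fatou} shows that $O(\log|m|)$ lifts suffice. Up to a constant, this is the number of $d^2$-adic digits of $m$ that the formula in \cite{MW} may have to read. Corollary~\ref{cor:main} applies equally to the twists of $z^2+i$, which can be obstructed, and to their analogues of any degree, period and preperiod.

\p{Methods} We repeatedly lift arcs that join marked points to infinity, as in the spider algorithm \cite{BFH,HS}. For an unobstructed map, some of the lifts are eventually disjoint from the Hubbard tree. The difficulty is to bound the waiting time without knowing how complicated that tree is.

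On a cycle that contains a critical point, we can halve intersection numbers at each circuit. For the other cycles we use Lemma~\ref{lem:escape}, which is the main estimate of the paper. It finds, within polynomially many lifts of a fixed graph, a run of lifts in which these cycles are far from the preperiodic marked and critical points that land on them. This holds whether or not $f$ is obstructed. In Section~\ref{sec:legs} we deduce that the lifted arcs are periodic outside a system of Levy disks, and we bound the size of the maximal Levy disks. Section~\ref{sec:proof} assembles the algorithm.

Several ingredients have precedents. The tree-like structure of the lifted graphs appears in Nekrashevych's work \cite{nek_book}. The pigeonhole argument in Proposition~\ref{prop:disks} is modeled on the search for a gap among short geodesics in \cite{DH}. Counting intersections with lifted arcs goes back at least to Pilgrim--Tan \cite{PT}, and was used algorithmically by Hlushchanka--Prochorov \cite{HP}.

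\p{Other recognition algorithms} Equivalence to a rational map, and equivalence of two post-critically finite branched covers, are known to be decidable \cite{BD,BBY,RSY,SY}. The closest work to ours is the tree lifting algorithm \cite{BLMW}, which also returns a Hubbard tree or an obstruction. It lifts a tree until the sequence becomes periodic and then searches nearby trees. To our knowledge, no polynomial bound uniform in $n$ and $d$ was known for any of these algorithms, even when all critical points are periodic.

There are also contraction results whose constants depend on the map. Nekrashevych proved contraction of mapping classes for hyperbolic polynomials \cite{nek_models}, and Wang--Zhang proved exponential decay of curves under a fixed post-critically finite polynomial \cite{WZ}. Decay of curves does not bound the complexity of the Hubbard tree in terms of the input, since this complexity is the quantity from which the decay starts.

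\section{Arcs and Hubbard trees}

We assume $n\geq3$. Otherwise there is no Levy disk, and there is only one tree up to isotopy.

\subsection{Legs and chords} A {\it leg} is a simple arc from a marked point to $\infty$. A {\it chord} is a simple arc from $\infty$ to $\infty$ with marked points on both sides. Arcs avoid $P$ except at their ends and are taken up to isotopy, or equivalently up to homotopy. A family of distinct, pairwise disjoint arcs has fewer than $3n$ members. A {\it lift} of a leg or chord is a path lift that is again a leg or chord. An {\it iterated lift} is a lift under some $f^k$ with $k\geq1$. An arc is {\it periodic} if it is an iterated lift of itself.

Let $X_0$ be the graph made of a small circle around each $p\in P$ and a {\it spoke} from $o$ to each circle, so that $x_p$ runs along one spoke and around its circle. Each spoke and each circle is an edge of length $1$. Fix a ray $\tau$ from $o$ to $\infty$ that is otherwise disjoint from $X_0$.

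Every leg, chord or closed curve is homotopic to an edge path in $X_0$, extended along $\tau$ at each infinite end and radially at a marked end. Its {\it length} is the least length of such an edge path. There are $n$ legs of length $1$, and they are pairwise disjoint. Let $\Lambda_k$ be the set of their lifts under $f^k$. Then $|\Lambda_k|<3n$, and $\Lambda_{k+1}$ is the set of lifts of members of $\Lambda_k$.

Set $X_k=f^{-k}(X_0)$. The wreath recursion defines a map $\iota:X_1\to X_0$ that sends the lifted spokes to $o$ and the other edges to the loops $w_{p,i}$. It is homotopic in $\C\setminus P$ to the inclusion, and it multiplies lengths by at most $3L$. The loop in $X_1$ around a marked point or around $\infty$ has length at most $3nd$. Its image is therefore conjugate to the corresponding loop in $X_0$ by a path of length at most $12ndL$. Adding such paths at the ends of a lifted arc, we obtain
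\begin{equation}\label{eq:K}
\operatorname{length}(\text{a lift of }a)\leq K\cdot\operatorname{length}(a).
\end{equation}
This holds for closed curves too, and it does not require $a$ to be simple.

\p{Coordinates} Fix an ideal triangulation with vertices $P\cup\{\infty\}$ whose dual graph is $X_0$ with $o$ expanded into a trivalent tree. We store simple arcs and curves by their normal coordinates in this triangulation. One plus the sum of the coordinates agrees with the length up to a factor $O(n)$. In particular, arcs of lengths $\ell$ and $\ell'$ have intersection number $O(n^2\ell\ell')$.

As in \cite{BLMW}, a {\it tree} contains $P$, has all its leaves in $P$, and has no unmarked vertex of valence $2$. We store it by its {\it dual chords}, one for each edge, each crossing the tree once.

\begin{lemma}\label{lem:compute}
The following can be done in time polynomial in $\|f\|$ and the size of the given data.
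\begin{enumerate}
\item Find the lifts of a simple arc or curve, with their degrees in the case of a curve.
\item Given pairwise disjoint arcs, find the planar graph that they form, its preimage under $f$, and the location of each marked point in both.
\item Find the coordinates of a simple arc or curve that is presented as a concatenation of these arcs, joined by turns about their endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two known results. First, the coordinates of a simple arc or curve can be converted in polynomial time into a straight-line program for its sequence of crossings with the triangulation \cite{EN,SSS}. Second, for words given by straight-line programs, one can compute letter counts, subwords, longest common prefixes, and free and cyclic reductions in polynomial time \cite{lohrey,plandowski,schleimer}.

A crossing sequence is converted to a path in $X_0$, and back, by substitution. To lift it, replace each rule by $d$ rules, one for each starting sheet, and then substitute the programs for the $w_{p,i}$. Cyclic reduction of the loop around an endpoint shows whether that endpoint is marked, and supplies the connecting path used in \eqref{eq:K}. Now reduce the crossing sequence, delete the initial and final parts that wind about the endpoints, and count. This proves (1), and the same reduction proves (3).

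For (2), the order of two arcs at a common endpoint is read from the first place where their crossing sequences differ. The preimage graph is determined by the permutations of the sheets. Marked points are located by winding numbers, which are signed letter counts.
\end{proof}

After each operation we keep only the coordinates. So by \eqref{eq:K}, one lift adds only $O(\log K)$ bits to our bound on each coordinate, and $\Lambda_k$ can be computed in time polynomial in $k$ and $\|f\|$.

\subsection{Hubbard trees} A periodic cycle in $P$ is a {\it Fatou cycle} if it contains a critical point, and a {\it Julia cycle} otherwise. A point that eventually maps into $P$ is called Fatou or Julia according to the cycle on which it lands. Let $J$ be the union of the Julia cycles. The marked points in a Levy disk are permuted by an iterate that is injective on the disk, so they lie in $J$.

In this subsection $f$ is unobstructed. Equivalences respect lifting, so we may assume that $f$ is a polynomial. Its {\it Hubbard tree} $H$ is the regulated hull of $P$ in the filled Julia set. A {\it corner} of $H$ is a sector between consecutive edges at a vertex. We use the following standard facts \cite{DH1,poirier}; the last two come from expansion of the orbifold metric.
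\begin{enumerate}
\item[(H1)] We have $f(H)\subseteq H$. If $H$ meets a bounded Fatou component $U$, then $H\cap\overline U$ is a finite union of closed internal rays.
\item[(H2)] Each corner at a marked Julia point contains an external ray landing at that point. The ray is periodic if the point is.
\item[(H3)] Consider a compact path that avoids $P$, except that it may start in $J$. The diameters of its lifts under $f^k$ tend uniformly to $0$.
\item[(H4)] No iterate of $f$ maps an arc in the Julia set homeomorphically onto itself.
\end{enumerate}

A leg is {\it good} if it can be drawn to meet $H$ only at its endpoint. There is one good leg for each corner at a marked point. Good legs are pairwise disjoint, and by (H1) their lifts are good. Call a leg $\gamma$ at a periodic point {\it recurrent} if, whenever $\gamma'$ is an iterated lift of $\gamma$ at a periodic point, $\gamma$ is also an iterated lift of $\gamma'$.

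\begin{lemma}\label{lem:hubbard}
Let $f$ be unobstructed.
\begin{enumerate}
\item Every leg at a periodic point has a good iterated lift at that point. Every periodic leg at a point of $J$ is good.
\item A leg at a periodic point is good if and only if it is recurrent. Every good leg is an iterated lift of a recurrent leg.
\item The dual chords of $H$ are the chords dual to edges with a marked endpoint, together with their iterated lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a leg at $p\in J$. Write it as a compact path followed by a tail in the basin of infinity. By (H3), a sufficiently high lift at $p$ is a path in a small disk about $p$, followed by a tail that misses $H$. Choose the disk to meet $H$ in a star. The path can then be redrawn off $H$, so the lift is good. Hence periodic legs at points of $J$ are good. Conversely, by (H2), a good leg at a point of $J$ is periodic, and a good leg at any Julia point is an iterated lift of a periodic leg. A leg at a point of $J$ has exactly one lift at a point of $J$, so for these legs periodic and recurrent mean the same thing.

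Now let $\gamma$ be a leg at a point $p$ of a Fatou cycle. Write it as a segment of an internal ray, a compact path, and a tail in the basin of infinity. Let $x$ be a marked point that eventually maps to $p$, and choose a corner at $x$. By (H1), the corner contains a closed internal ray that meets $H$ only at $x$. If $f^k(x)=p$, the lifts of $\gamma$ at $x$ leave along equally spaced internal rays, and their number tends to infinity with $k$. By (H3) and local connectivity, for large $k$ the lifts closest to the chosen ray miss $H\setminus\{x\}$. So every good leg at $x$ is an iterated lift of $\gamma$. This shows that good legs on the cycle are recurrent. A recurrent leg is an iterated lift of a good one, and so is good. We have proved (1) and (2).

A lift of a dual chord crosses $f^{-1}(H)\supseteq H$ once, so it is a dual chord. Conversely, let $e$ be a closed edge of $H$. Suppose that no $f^k(e)$ contains a marked point. Then $e$ lies in the Julia set, and each $f^k$ maps it injectively to an arc between two branch points of $H$. There are finitely many such arcs, which contradicts (H4). So some $f^k(e)$ contains a segment of an edge $e'$ that has a marked endpoint. Draw the chord dual to $e'$ through a generic point of that segment. One of its lifts under $f^k$ is dual to $e$.
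\end{proof}

\section{Distance estimates}\label{sec:distance}

In this section $f$ may be obstructed, and we assume that $J$ is nonempty.

\p{The lifted graphs} The graph $X_k$ contains a cycle $C_k(x)$ around each $x\in f^{-k}(P)$, whose length is the local degree of $f^k$ at $x$. These cycles are disjoint. Collapsing the disks that they bound turns $X_k$ into a tree $Y_k$, which is the preimage under $f^k$ of a star with leaves $P$. If $x\in J$, then $C_k(x)$ has length $1$. If $x$ is a marked Fatou point, then any $n$ consecutive points of its orbit include a critical point, so $C_k(x)$ has length at least
$$\lambda_k=2^{\lfloor k/n\rfloor}.$$
Let $d_k(x,y)$ be the distance in $X_k$ between $C_k(x)$ and $C_k(y)$. Since $f:X_k\to X_{k-1}$ is a covering,
\begin{equation}\label{eq:monotone}
d_k(x,y)\geq d_{k-1}(f(x),f(y)).
\end{equation}

\begin{lemma}\label{lem:geodesic}
Let $x\neq y$ and $d_k(x,y)\leq\lambda_{k-1}/2$. If no Julia critical point of $f$ lies strictly between $x$ and $y$ in $Y_k$, then $f(x)\neq f(y)$ and equality holds in \eqref{eq:monotone}.
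\end{lemma}

\begin{proof}
Consider a path between cycles that begins and ends with spokes. It is a shortest path between distinct cycles exactly when it is immersed and goes at most halfway around a cycle on each visit. A shortest path from $C_k(x)$ to $C_k(y)$ has these properties, and so does its image. Indeed, $f$ is an isometry on the cycle around a noncritical point, and it maps the cycle around a Fatou critical point onto a cycle of length at least $\lambda_{k-1}$.
\end{proof}

For $k\geq1$, let $e_k$ be the least value of $d_k(r,x)$, where $r\in J$ and $x$ is a Julia point of $f^{-1}(P)\setminus J$. The latter points include all Julia critical points. Call the time $k$ {\it $R$-clear} if
$$e_k>R\qquad\text{and}\qquad\lambda_{k-1}\geq8nR.$$

\begin{lemma}\label{lem:escape}
For every $R\geq n$, there are $n+1$ consecutive $R$-clear times among the first $O(n^3\log^2R)$.
\end{lemma}

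\begin{proof}
We discard the first $O(n\log R)$ times, so that $\lambda_{k-1}\geq8nR$ throughout. Set
$$\Omega_k=\prod_{\{r,q\}\subseteq J,\ r\neq q}\min\bigl(d_k(r,q),2R\bigr).$$
Since $f$ permutes $J$, inequality \eqref{eq:monotone} matches each factor of $\Omega_k$ with a factor of $\Omega_{k-1}$ that is no larger. Call $k$ a {\it jump} if $\Omega_k>\frac43\Omega_{k-1}$. Since $1\leq\Omega_k\leq(2R)^{n^2}$, there are $O(n^2\log R)$ jumps in all.

We claim that if $k$ is not a jump, then
\begin{equation}\label{eq:growth}
d_k(r,x)\geq\tfrac32\min(R,e_k)\qquad\text{for all }r\in J\text{ and }x\in f^{-1}(J)\setminus J.
\end{equation}
We may assume that $d_k(r,x)<\frac32R$. Let $q$ be the point of $J$ with $f(q)=f(x)$; possibly $q=r$. Since $k$ is not a jump,
$$\min\bigl(d_k(r,q),2R\bigr)\leq\tfrac43\,d_{k-1}(f(r),f(q))\leq\tfrac43\,d_k(r,x)<2R.$$
Thus $d_k(r,q)\leq\frac43d_k(r,x)$. The cycle $C_k(r)$ has only one vertex, so the triangle inequality gives $d_k(q,x)<4R$.

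Since $f(q)=f(x)$, Lemma~\ref{lem:geodesic} provides a Julia critical point strictly between $q$ and $x$ in $Y_k$. Let $c$ be the one nearest to $q$. Applying the lemma to $q$ and $c$, we get
$$d_k(c,x)\geq d_{k-1}(f(c),f(q))=d_k(c,q)\geq e_k.$$
We also have $d_k(r,c)\geq e_k$. Because $Y_k$ is a tree, $c$ separates $r$ from $x$ or from $q$. In the first case $d_k(r,x)\geq2e_k$. In the second case $d_k(r,q)\geq2e_k$, so $d_k(r,x)\geq\frac32e_k$. This proves \eqref{eq:growth}.

Suppose next that $e_k\leq R$ and that none of $k-n+1,\dots,k$ is a jump. Choose $r$ and $x$ with $d_k(r,x)=e_k$. There is $0\leq j<n$ with $f^j(x)\in f^{-1}(J)\setminus J$. By \eqref{eq:monotone} and \eqref{eq:growth},
$$e_k\geq\tfrac32\min(R,e_{k-j}).$$
Therefore $j\geq1$ and $e_{k-j}\leq\frac23e_k$. Distances are at least $1$, so this step can be repeated at most $\log_{3/2}R$ times. It follows that in a run of times with no jump, all but the first $O(n\log R)$ are $R$-clear. By the bound on the number of jumps, a long enough run occurs among the first $O(n^3\log^2R)$ times.
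\end{proof}

\p{Invariant disks} An {\it invariant system} is a family of disjoint closed disks, each meeting $J$, whose union meets $P$ exactly in $J$, and which are permuted homeomorphically by a map isotopic to $f$. Any member with at least two marked points is a Levy disk.

For an integer $\rho\geq1$, let $B_k(\rho)$ be the closed $\rho$-neighborhood in $X_k$ of $\bigcup_{r\in J}C_k(r)$. Fill in each cycle contained in $B_k(\rho)$ and take a thin regular neighborhood. The result is a family of disjoint disks, which we denote by $\D_k(\rho)$.

\begin{proposition}\label{prop:disks}
For every integer $\rho\geq1$, there are $k=O\bigl(n^3\log^2(K^n\rho)\bigr)$ and $0\leq i\leq n$ such that $\D_k(K^i\rho)$ is an invariant system.
\end{proposition}

\begin{proof}
Let $R=K^n\rho$. Suppose first that $k$ is $R$-clear and $\rho'\leq R$. Then $B_k(\rho')$ misses the cycles around the Julia points of $f^{-1}(P)\setminus J$. It meets any other cycle in total length at most $2nR<\lambda_{k-1}$. Hence the marked points in $\D_k(\rho')$ are exactly those of $J$.

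Moreover, $f$ is injective on each component of $B_k(\rho')$. Otherwise some embedded arc in that component would map to a closed immersed path, and that path would go all the way around a cycle of $X_{k-1}$. The arc would have to do this along the cycle around a critical point. This point cannot be Julia, and if it is Fatou then the image cycle is too long. The cycles contained in $B_k(\rho')$ thus surround noncritical points, and $f$ is injective on each disk of $\D_k(\rho')$.

Next, lift $\iota$ and its homotopy by $f^k$. This gives a $3L$-Lipschitz map $\iota_k:X_{k+1}\to X_k$ that is homotopic to the inclusion in $\C\setminus f^{-k}(P)$. For $r\in J$, the loop $\iota_k(C_{k+1}(r))$ is homotopic to $C_k(r)$, so it meets $C_k(r)$. Therefore
\begin{equation}\label{eq:nested}
\iota_k\bigl(B_{k+1}(\rho')\bigr)\subseteq B_k(K\rho').
\end{equation}

Let $k_1-n,\dots,k_1$ be the times from Lemma~\ref{lem:escape}, and set $\D^i=\D_{k_1-i}(K^i\rho)$ for $0\leq i\leq n$. Each $\D^i$ partitions $J$ into blocks. By \eqref{eq:nested}, these partitions become coarser as $i$ increases. So $\D^{i-1}$ and $\D^i$ give the same partition for some $i$. Again by \eqref{eq:nested}, the boundary of each disk of $\D^{i-1}$ is homotopic into the disk of $\D^i$ with the same marked points. The two families are therefore isotopic.

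Finally, $f$ maps each disk of $\D^{i-1}$ injectively into a disk of $\D^i$. Since $f$ permutes $J$, it permutes the blocks. So each image disk has the same marked points as the disk of $\D^i$ that contains it, and is isotopic to that disk. Thus $\D^i$ is an invariant system.
\end{proof}

\section{Invariant legs}\label{sec:legs}

We now find periodic legs, first on the Fatou cycles and then on the Julia cycles. We then use them to bound the Levy disks.

\begin{lemma}\label{lem:fatou}
Each Fatou cycle carries a periodic leg whose iterated lifts all belong to $\Lambda_0\cup\dots\cup\Lambda_k$, where $k=O(n^2\log K)$.
\end{lemma}

\begin{proof}
We choose legs $\gamma_j\in\Lambda_j$ on the cycle, each a lift of the one before. The choices up to $\gamma_{3n}$ are arbitrary. For $j\geq3n$, set
$$I_j=\sum_{s=1}^{3n}i(\gamma_j,\gamma_{j-s}),$$
where $i(\cdot,\cdot)$ is the least number of interior intersections. By \eqref{eq:K}, $I_{3n}\leq K^{O(n)}$.

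Let $\delta$ be the local degree of $f$ at the point of the cycle that maps to the endpoint of $\gamma_j$. Then $\gamma_j$ has $\delta$ lifts $\gamma'$ at that point. The arc $\gamma_{j+1-s}$ maps homeomorphically onto $\gamma_{j-s}$, so
$$\sum_{\gamma'}i(\gamma',\gamma_{j+1-s})\leq i(\gamma_j,\gamma_{j-s}).$$
We can therefore choose $\gamma_{j+1}$ with $I_{j+1}\leq I_j/\delta$. Since $\delta\geq2$ at least once every $n$ steps, $I_j=0$ from some time $O(n^2\log K)$ onward. From then on, any $3n+1$ consecutive legs are pairwise disjoint, so two of them coincide. This gives a leg $\gamma$ that is a lift of itself under $f^s$, for some $s\leq3n$.

Let $A_j$ be the set of lifts of $\gamma$ under $f^j$. Then $A_0\subseteq A_s\subseteq A_{2s}\subseteq\cdots$, and each of these sets has fewer than $3n$ members. So two consecutive ones agree within $3n$ steps. Since $A_j$ determines $A_{j+1}$, every iterated lift of $\gamma$ lies in some $A_j$ with $j=O(n^2)$.
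\end{proof}

Given an invariant system $\D$, an {\it outer leg} is an arc from $\partial\D$ to $\infty$ whose interior avoids $\D\cup P$. Isotopies may slide its end along $\partial\D$. Each outer leg has exactly one lift that starts on $\D$, and this lift is again an outer leg.

\begin{lemma}\label{lem:julia}
Suppose that $J\neq\emptyset$. There are $N=O(n^5\log^2K)$, an invariant system $\D$, and a family of disjoint outer legs, with the following properties.
\begin{enumerate}
\item The outer legs are permuted by lifting, and each disk has at least one.
\item Each of them is the part outside $\D$ of a leg in $\Lambda_0\cup\dots\cup\Lambda_N$.
\item The curves $\partial\D$ have length $K^{O(N)}$. Each point of $J$ has a leg of length $K^{O(N)}$ that runs inside $\D$ and then along one of the outer legs.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:disks} with $\rho=K^{3n}$. We obtain an invariant system $\D=\D_k(\rho')$ with $\rho'\geq K^{3n}$ and $k=O(n^5\log^2K)$. Let $N=k+3n$.

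For $s\leq3n$, the legs in $\Lambda_s$ have length at most $\rho'$, by \eqref{eq:K}. Lift them by $f^k$. We see that each leg in $\Lambda_{k+s}$ at a point of $J$ is homotopic to a path in $\D$ followed by a component of $f^{-k}(\tau)$. These components are pairwise disjoint and meet $X_k$ only at their starting points. So the parts of these legs outside $\D$ are outer legs, and any two are equal or disjoint.

The isotopy class of the outer part depends only on the homotopy class of the leg, and taking outer parts commutes with lifting. Start with such a leg in $\Lambda_k$ and lift it $3n$ times along its Julia cycle. Two of the resulting $3n+1$ outer legs coincide. So each cycle of disks carries a periodic cycle of outer legs, which proves (1) and (2).

The curves and legs in (3) can be drawn to pass at most twice over each of the $2nd^k$ edges of $X_k$. They are then lifts under $f^k$ of paths of length at most $4nd^k$, and (3) follows from \eqref{eq:K}.
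\end{proof}

From now on we take $N=O(n^5\log^2K)$ to be an explicit upper bound that serves in both Lemma~\ref{lem:fatou} and Lemma~\ref{lem:julia}.

\begin{proposition}\label{prop:good}
If $f$ is unobstructed, then $\Lambda_N$ contains a good leg on each periodic cycle in $P$.
\end{proposition}

\begin{proof}
Lifts of good legs are good, so it suffices to find such a leg in some $\Lambda_k$ with $k\leq N$. For a Fatou cycle, combine Lemma~\ref{lem:fatou} with Lemma~\ref{lem:hubbard}(1). For a Julia cycle, note that each disk in Lemma~\ref{lem:julia} contains just one marked point, since there are no Levy disks. The outer legs therefore extend to periodic legs, and these are good by Lemma~\ref{lem:hubbard}(1).
\end{proof}

The system in Lemma~\ref{lem:julia} need not contain every Levy disk. The next proposition shows that a single increase of the radius captures all of them.

\begin{proposition}\label{prop:levy}
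There is an integer $W=K^{O(N)}$ such that, for every Levy disk $E$ and every $k\geq0$, the curve $\partial E$ is homotopic into $B_k(W)$.
\end{proposition}

\begin{proof}
Call a path or curve {\it short} if, up to homotopy, it crosses the triangulation $K^{O(N)}$ times. Call a path between points of $J$ {\it persistent} if, under every iterate of $f$, its lift that starts in $J$ also ends in $J$. We will write $\partial E$ in terms of short persistent paths.

Let $G$ be the union of the disks $\D$ and the outer legs from Lemma~\ref{lem:julia}. After an isotopy, $f$ permutes the components of $G$ homeomorphically. Then $G$ is a union of components of $f^{-j}(G)$ for each $j$.

\medskip\noindent{\it Step 1: cutting the curve.} The curve $\partial E$ belongs to a cycle of isotopy classes, each a degree one lift of the next. Among all simple curves in these classes, choose $C$ so that $C\cap G$ has the fewest components. This intersection is nonempty, since $C$ separates a point of $J$ from $\infty$. Let $C^j$ be the degree one lift of $C$ under $f^j$ along the cycle.

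The components of $C^j\cap f^{-j}(G)$ correspond bijectively to those of $C\cap G$. By minimality, they all lie in $G$. Slide the ends of each arc of $C^j\setminus G$ along the outer legs to $\partial\D$. This writes $C^j$ as a concatenation of paths in $\D$ and arcs $\alpha$ with both ends on $\partial\D$. Since the same holds for every $C^{j+k}$, each iterated lift of $\alpha$ that starts on $\D$ also ends on $\D$.

\medskip\noindent{\it Step 2: for large $j$, the arcs $\alpha$ are short.} We choose pairwise disjoint short legs, one from each disk of $\D$ and one from each point $x\in P\setminus J$, that the arcs $\alpha$ do not cross. For a disk, use a leg from Lemma~\ref{lem:julia}(3).

If $x$ is Julia, use a lift under $f^n$ of such a leg at $f^n(x)$. It lies in $f^{-n}(G)\setminus G$, so it misses $C^j$ for $j\geq n$. These lifts can be drawn disjointly, because the legs of Lemma~\ref{lem:julia}(3) in each disk can be drawn along one spanning tree of the corresponding subgraph.

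If $x$ is Fatou, we use the periodic legs of Lemma~\ref{lem:fatou}. Fix an iterated lift of one of them at each point of each Fatou cycle, in general position. The leg fixed at $f^j(x)$ has at least $\lambda_j$ lifts under $f^j$ at $x$, and all of them are short. On the other hand, $f^j$ is injective on $C^j$ and on each lifted leg, and it is at most $d^n$-to-one on $f^{-n}(G)$. So the number of these lifts that meet $C^j$, or $f^{-n}(G)$, or a previously chosen Fatou leg, is bounded independently of $j$. For large $j$ we can choose one that meets none of them.

The chosen legs cut $\C\setminus\D$ into a disk. Replace these legs, and the boundaries of the Levy disks in $\D$, by hyperbolic geodesics in $\C\setminus P$. Geodesics form no bigons, and there is only one chosen leg for each disk. So outside $\D$ this replacement is an isotopy of the whole configuration. The boundary of the cut disk is now short. Each $\alpha$ is homotopic to a part of this boundary, and so it is short once its ends are allowed to slide along $\partial\D$.

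\medskip\noindent{\it Step 3: lifting.} The triangulation cuts each disk $D$ of $\D$ into $K^{O(N)}$ pieces. So any point of $D$ is joined to a marked point by a short path in $D$, and $\pi_1(D\setminus P)$ is generated by short loops. By Steps 1 and 2, for large $j$ the curve $C^j$ is homotopic to a concatenation of short persistent paths, joined by turns around points of $J$.

Represent these paths in $X_0$, with length at most $W=K^{O(N)}$, and lift by $f^k$. Each lifted path begins on a cycle $C_k(r)$ with $r\in J$. Hence $C^{j+k}$ is homotopic into $B_k(W)$. For a suitable large $j$, this curve is isotopic to $\partial E$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm first searches for Levy disks. If there are none, it finds the good legs and then the Hubbard tree. Every arc below results from polynomially many lifts and a bounded number of rounds of concatenation. By \eqref{eq:K}, all coordinates have polynomially many bits, so each use of Lemma~\ref{lem:compute} takes time $\|f\|^{O(1)}$.

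\medskip\noindent{\it Step 1: distances.} If $J$ is empty, there are no Levy disks and we go to Step 3. Otherwise we need the distances $d_k$ between points of $J$, although $X_k$ has exponentially many edges.

Let $T_k$ be the hull of $P$ in $Y_k$. This is the $k$th tree produced from a star by the tree lifting algorithm \cite{BLMW}. Label each edge of $T_k$ with the distance in $X_k$ between its ends. Label each corner with the length of the part of the corresponding cycle that lies in that corner, using $0$ at preimages of $o$.

By Lemma~\ref{lem:compute}, we can compute $f^{-1}(T_k)$ with its marked points, and it inherits these labels. We pass to $T_{k+1}$ by two operations. When we remove a branch without marked points, we add the labels of the two corners beside it. When we erase an unmarked vertex of valence $2$, we add the labels of its two edges and the smaller of its two corner labels. So we obtain $T_k$ and its labels in time polynomial in $k$ and $\|f\|$.

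A shortest path in $X_k$ between marked cycles follows $T_k$ and passes each vertex on the shorter side. The labels therefore determine its length and its homotopy class, up to the choice of side in the case of a tie.

\medskip\noindent{\it Step 2: Levy disks.} Let $W$ be as in Proposition~\ref{prop:levy}. Consider each pair $(k,i)$ in the range allowed by Proposition~\ref{prop:disks} for $\rho=W$. Since $\log W=O(N\log K)$, there are polynomially many pairs.

For each pair, join the cycles $C_k(r)$ and $C_k(q)$ by a shortest path whenever $r,q\in J$ and $d_k(r,q)\leq2K^iW$. Take the outer boundaries of those components that surround at least two marked points. These curves cross the dual chords of $T_k$ polynomially many times, so Lemma~\ref{lem:compute} gives their coordinates. By lifting the curves, test whether they bound the Levy disks of an invariant system. Among the systems that pass, keep one that divides $J$ into the fewest blocks.

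For the pair given by Proposition~\ref{prop:disks}, this construction yields the invariant system $\D=\D_k(K^iW)$, up to isotopy. Indeed, each component that we built lies in a disk of $\D$ and surrounds the same marked points. By Proposition~\ref{prop:levy}, every Levy disk is isotopic into $\D$. So every system that passes is isotopic into $\D$, and the one we keep is isotopic to $\D$. If it contains Levy disks, we return them. If not, $f$ is unobstructed.

\medskip\noindent{\it Step 3: good legs.} We can test whether a leg at a periodic point is good as follows. Generate its iterated lifts, and reject the leg if $3n$ distinct ones appear. Otherwise we have found all of them, and we check recurrence. This test is correct by Lemma~\ref{lem:hubbard}(2).

Compute $\Lambda_N$ and test its legs at periodic points. By Proposition~\ref{prop:good}, we find a good leg on each periodic cycle. Among their iterated lifts, choose one good leg at each marked point. These $n$ legs cut the plane into a polygon with $n$ marked vertices and $n$ vertices at $\infty$.

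Good legs are pairwise disjoint, so every good leg is one of the $n^2$ sides or diagonals that join a marked vertex to a vertex at $\infty$. Test those that start at periodic points, and add the iterated lifts of the ones that pass. By Lemma~\ref{lem:hubbard}(2), we now have all the good legs.

\medskip\noindent{\it Step 4: the tree.} Exactly one edge of $H$ lies between two consecutive good legs at a marked point $p$. (If $p$ has only one good leg, we use it twice.) The chord dual to this edge comes in along the first leg, turns around $p$, and leaves along the second. Compute these chords and add their lifts until nothing new appears. This takes fewer than $3n$ rounds, and by Lemma~\ref{lem:hubbard}(3) the result is the set of dual chords of $H$. Lemma~\ref{lem:compute}(2) then gives $f^{-1}(H)\to H$.

By \eqref{eq:K}, these chords have length $K^{N+O(n)}$. So each coordinate has $O(n^5\log^3K)$ bits.
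\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), apply the theorem to both maps. If one is obstructed, they are not equivalent. Otherwise, consider the planar tree $f^{-1}(H)$, its marked points, and its map onto their hull $H$. An equivalence preserves these data, by the uniqueness of the polynomial. Conversely, they determine $f$ up to equivalence, by the Alexander method \cite{BLMW}. An isomorphism of planar trees is determined by the image of one oriented edge, so there are $O(nd)$ isomorphisms to try.

For (2), let $g=D_1^{m_1}\cdots D_r^{m_r}$. The mapping class $D_j^{-m_j}$ conjugates each generator by a product of at most two powers of words of length $2$. By repeated squaring, it is described by a straight-line program with $O(n+\log(2+|m_j|))$ rules. Composing these programs gives programs of polynomial size for the words $g^{-1}(x_p)$. The lifts of $x_p$ under $gf$ are the lifts of $g^{-1}(x_p)$ under $f$, which we compute as in Lemma~\ref{lem:compute}. This gives a wreath recursion for $gf$ in polynomial time, and Theorem~\ref{thm:main} applies.
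\end{proof}

\end{document}
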